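# The k-linear restriction conjecture for k < d, including the endpoint

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp $k$-linear extension estimate from $L^2$ for transversal positively curved hypersurfaces in $\mathbb R^d$, and for transversal pieces of the cone. It holds for every $2\le k<d$ in the full conjectured range $p\ge 2(d+k)/(d+k-2)$, endpoint included. Under Bejenaru's more general curvature condition we obtain the full open range.

## 1. Introduction

Let $S_1,\dots,S_k$ be compact pieces of smooth hypersurfaces in $\mathbb R^d$, and let $E_jf(x)=\int_{S_j}e^{ix\cdot\zeta}f\,d\sigma$. We study the estimate
$$\Big\|\prod_{j=1}^k|E_jf_j|^{1/k}\Big\|_{L^p(\mathbb R^d)}\le C\prod_{j=1}^k\|f_j\|_{L^2(S_j)}^{1/k}.\tag{1}$$
Consider the following conditions, imposed for all choices of $\zeta_j\in S_j$.

- **(T)** The normals at $\zeta_1,\dots,\zeta_k$ are linearly independent.
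- **(N)** The second fundamental form of each $S_j$ at $\zeta_j$ is nondegenerate on the common tangent space $\bigcap_iT_{\zeta_i}S_i$.
- **(D)** Each of these restricted forms is definite.

Given (T), condition (D) holds for spheres, elliptic paraboloids and all other positively curved hypersurfaces. It also holds for the light cone when $k\ge2$.

Testing (1) on a box with $k$ sides of length $r$ and $d-k$ sides of length $r^{1/2}$ gives the necessary condition
$$p\ge p_k:=\frac{2(d+k)}{d+k-2}.$$
Sufficiency for $k=2$ is the Machedon–Klainerman conjecture. For general $k$ it was conjectured by Bennett [Ben] for positively curved hypersurfaces, and by Bejenaru under (T) and (N); see [Be3].

**Theorem.** *Let $2\le k<d$ and assume (T).*

*(a) If (N) holds, then (1) holds for all $p>p_k$.*

*(b) If (D) holds, then (1) holds for all $p\ge p_k$.*

### Previous results

- For $k=2$, the range $p>p_2$ is due to Wolff [W] for the cone and to Tao [T2] for elliptic surfaces. See [SL, V, Be1] for other surfaces. The endpoint is due to Tao [T1] for the cone, and is obtained for the paraboloid in preprints of J. Lee [JL] and Yang [Y].
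- Part (a) was proved by Bejenaru [Be3] for $k=d-1$, and in a recent preprint of Temur [Te] for $k=d-2$. Bejenaru [Be2] treated all $k$ for a special class of surfaces, which excludes the sphere, paraboloid and cone.
- Guth [G3] proved a weaker substitute for (1), the $k$-broad estimate, for all $k$. Ou and Wang [OW] did so for the cone.
- For $k=d$, Bennett, Carbery and Tao [BCT] proved (1) on balls of radius $R$ with a loss $R^\varepsilon$, and Tao [T3] proved it for $p>p_d$. We do not treat the endpoint for $k=d$.

Tacy's preprint [Tac] states the estimate with an $R^\varepsilon$ loss for all $k$, by a different method. I could not verify that argument. It uses $PQ+QP\ge0$ for two orthogonal projections, which forces them to commute, and they do not appear to commute when there are more than two factors.

Apart from that claim, part (a) is, to my knowledge, new for $3\le k\le d-3$. Part (b) is new for every $k\ge3$. For $k=2$ it gives the endpoint left open in [T2] for all elliptic surfaces, including the sphere.

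### Method

We use polynomial partitioning and a form of Guth's transverse equidistribution [G3, GHI]. The obstacle to a multilinear estimate is that some factors may be tangent to a variety while others are not. We show that equidistribution of one tangent factor suffices, provided cells and transverse layers are counted together for the other factors. A descent through varieties with a gain from steep factors, but without layers, also appears in [Te].

Under (D), each partitioning step gains a power except in one configuration, a $k$-dimensional slab. There a heat flow argument gives an estimate with no loss. Distant slabs are almost orthogonal, and this removes the remaining loss.

### Results used

**(I) Polynomial partitioning** [G2]. Given $0\le w\in L^1(\mathbb R^m)$ and $K\ge1$, there is a nonzero polynomial $P$ of degree at most $K$ such that each component of $\{P\neq0\}$ carries at most $C_mK^{-m}\int w$.

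**(II) Quasiconvex decomposition** [KP]. A semialgebraic family of subsets of $\mathbb R^d$ splits into finitely many semialgebraic families with the following property. Any two points $x,x'$ of a member are joined inside it by a piecewise smooth arc of length at most $C_d|x-x'|$.

**(III) Endpoint multilinear Kakeya** [G1]. If $\mathbb T_j$ are families of unit cylinders in $\mathbb R^k$ with directions close to $e_j$, and $\mu_T\ge0$, then
$$\int\prod_{j=1}^k\Big(\sum_{T\in\mathbb T_j}\mu_T1_T\Big)^{1/(k-1)}\lesssim\prod_{j=1}^k\Big(\sum_{T\in\mathbb T_j}\mu_T\Big)^{1/(k-1)}.$$

**(IV) Epsilon removal** [Be4, Theorem 1.1], used only for (a). Under (T) and (N), if (1) holds at $p_k$ on all balls of radius $R\ge1$ with constant $C_\varepsilon R^\varepsilon$ for every $\varepsilon>0$, then it holds globally for $p>p_k$.

We also use quantifier elimination, semialgebraic choice, $C^1$ stratification and piecewise monotonicity of semialgebraic functions. These are uniform in the *complexity*, meaning the number and degrees of the defining polynomials.

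## 2. Waves and packets

Put
$$n=d-1,\qquad s=\frac{d+k}2,\qquad q=\frac{p_k}{2k}=\frac{s}{k(s-1)}.$$
Since $s>k$, we have $1/k<q<1/(k-1)$. Fix $b\in(q,1/(k-1))$. Cubes are axis-parallel, $\pi_V$ is orthogonal projection onto $V$, and $\langle x\rangle=1+|x|$.

By compactness and a finite partition, it suffices to prove each estimate near a given tuple $(\zeta_1,\dots,\zeta_k)$. Translate the surfaces and make a linear change of variables so that $S_j$ is a graph
$$\zeta(\xi)=\xi+\varphi_j(\xi)e_j,\qquad \xi\in e_j^\perp\cong\mathbb R^n,\qquad \varphi_j(0)=0,\quad\nabla\varphi_j(0)=0.$$
The common tangent space is then $Y_0=\operatorname{span}(e_{k+1},\dots,e_d)$. We regard Hessians of $\varphi_j$ as $d\times d$ matrices with zero $j$th row and column. Put $H_j=D^2\varphi_j(0)$ and $v(\xi)=e_j-\nabla\varphi_j(\xi)$.

Fix small constants $1\gg\eta\gg\gamma\gg\gamma'$, depending only on $d$ and the $\varphi_j$. The frequency radius $\delta\ll\gamma'$ will be chosen later. In Sections 2 and 3, implicit constants are independent of $\delta$, and the scale $r$ is large in terms of $\delta$.

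A *wave* of type $j$ and radius $\delta'\le2\delta$ is a function
$$u(x)=(2\pi)^{-n/2}\int_{|\xi|\le\delta'}e^{ix\cdot\zeta(\xi)}f(\xi)\,d\xi,$$
where $f$ takes values in a separable Hilbert space. Its *mass* $M(u)=\|f\|_2^2$ equals $\int_{x_j=t}|u|^2$ for every $t$. We say that $u$ *dominates* $U$ on a set if $|U|\le|u|$ there.

**Lemma 1.** *Write $\zeta=(\zeta',\zeta'')\in\mathbb R^{d-l}\times\mathbb R^l$. Let $\ell\ge1$, let $\Omega\subset\mathbb R^{d-l}$ be a ball of radius at least $1/\ell$, and let $g:\Omega\to\mathbb R^l$ be $O(1)$-Lipschitz. On any cube of side $\ell$, a function $U$ is dominated by some $\int_\Omega e^{ix\cdot(\zeta',g(\zeta'))}f(\zeta')\,d\zeta'$ with*
$$\|f\|_2^2\lesssim\ell^{-l}\int_{\zeta'\in\Omega}\langle\ell(\zeta''-g(\zeta'))\rangle^{2d}|\hat U|^2+\ell^d\Big(\int_{\zeta'\notin\Omega}|\hat U|\Big)^2.$$

*Proof.* Foliate $\{\zeta'\in\Omega\}$ by the graphs $\zeta''=g(\zeta')+\tau$. Apply Cauchy–Schwarz in $\tau$ with weight $\langle\ell\tau\rangle^{2d}$, and regard $\tau$ as a Hilbert space variable. This gives the first term.

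The rest of $U$ is bounded by $\int_{\zeta'\notin\Omega}|\hat U|$. On the cube, the constant $1$ is dominated using data supported in a ball of radius $\sim1/\ell$ with squared norm $O(\ell^d)$. Take the direct sum. ∎

Fix a cube $Q$ of side $r$ with centre $x_Q$. A *tube* $T$ is specified by a frequency $\xi_T\in r^{-1/2}\mathbb Z^n$ and a centre $x_T\in x_Q+r^{1/2}\mathbb Z^n$. Write $v_T=v(\xi_T)$ and $\zeta_T=\zeta(\xi_T)$. The tube is the image of $[-1,1]\times[-1,1]^n$ under
$$(\tau,w)\mapsto x=x_T+r\tau v_T+r^{1/2}w.$$
We consider only tubes meeting $Q$. A *packet* of weight $\mu_T$ and order $N\ge20d$ is a function
$$u_T(x)=r^{-n/4}e^{ix\cdot\zeta_T}A_T(\tau,w),\qquad \operatorname{supp}A_T\subset[-1,1]^d,\qquad\|A_T\|_{C^N}^2\le\mu_T.$$
In particular, $u_T$ vanishes outside $T$.

**Lemma 2.** *(i) On $Q$, a wave $u$ of radius $\delta'$ is a sum of packets of order $50d$, with $|\xi_T|\le\delta'+O(r^{-1/2})$ and $\sum\mu_T\lesssim M(u)$.*

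*Now let $U=\sum u_T$ be any sum of packets on distinct tubes with such frequencies.*

*(ii) On $Q$, $U$ is dominated by a wave of radius $\delta'+r^{-1/3}$ and mass $\lesssim\sum\mu_T$.*

*(iii) Let $\Delta$ be a cube of side $r^{1/2}$, and let $\chi_\Delta$ be a bump equal to $1$ on $\Delta$ and supported in $2\Delta$. Let $\mu(\Delta)$ be the total weight of the tubes meeting $2\Delta$, and $\Xi$ the set of their $\zeta_T$. Then*
$$\int\langle r^{1/2}\operatorname{dist}(\zeta,\Xi)\rangle^{2d}|\widehat{\chi_\Delta U}|^2\lesssim r^{1/2}\mu(\Delta),\qquad\int_{\operatorname{dist}(\zeta,\Xi)>r^{-1/3}}|\widehat{\chi_\Delta U}|\lesssim r^{-2d}\mu(\Delta)^{1/2}.$$

*Proof.* (i) Split $f$ over the cubes of side $r^{-1/2}$ centred at lattice points $\xi_0$, so that $u=\sum u_{\xi_0}$. In the coordinates $(\tau,w)$ centred at $x_Q$, the function $r^{n/4}e^{-ix\cdot\zeta(\xi_0)}u_{\xi_0}$ has Fourier support in a fixed ball. Its squared $L^2_w$ norm is $M(u_{\xi_0})$. Multiply it by a cutoff in $\tau$ and a unit partition of unity in $w$, and apply Sobolev embedding.

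(ii) Let $U_{\xi_0}$ collect the packets of frequency $\xi_0$. With $\xi=\pi_{e_j^\perp}\zeta$, put
$$W_{\xi_0}(\zeta)=1+r^{1/2}|\xi-\xi_0|+r|v(\xi_0)\cdot(\zeta-\zeta(\xi_0))|.$$
Parallel tubes have bounded overlap, so Plancherel gives $\int W_{\xi_0}^{6d}|\hat U_{\xi_0}|^2\lesssim r\sum_{\xi_T=\xi_0}\mu_T$. We have $\sum_{\xi_0}W_{\xi_0}^{-2d}\lesssim1$, and $\langle r(\zeta_j-\varphi_j(\xi))\rangle\lesssim W_{\xi_0}^2$ by Taylor's formula. Cauchy–Schwarz therefore bounds the first term of Lemma 1, with $l=1$ and $\ell=r$, by $O(\sum\mu_T)$.

Each packet contributes $O(r^{-3d}\mu_T^{1/2})$ to the tail integral, and there are $O(r^n)$ tubes. This bounds the second term.

(iii) Only $O(1)$ tubes of each frequency meet $2\Delta$, and
$$|\widehat{\chi_\Delta u_T}(\zeta)|\lesssim\mu_T^{1/2}r^{d/2-n/4}\langle r^{1/2}(\zeta-\zeta_T)\rangle^{-20d}.$$
Both bounds follow by Cauchy–Schwarz. ∎

## 3. Tubes near a semialgebraic set

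Call $Z$ *flat over* a subspace $V$ if $|\pi_{V^\perp}(x-x')|\le\gamma'|x-x'|$ for all $x,x'\in Z$.

A semialgebraic set of dimension at most $m$ and complexity $D$ is a union of $O_D(1)$ sets of complexity $O_D(1)$, each flat over some $m$-dimensional subspace. To see this, stratify it, divide the strata according to the approximate position of the tangent space, apply (II), and integrate along the arcs.

A flat set is a Lipschitz graph over a subset of $V$. We extend Lipschitz maps coordinatewise by the formula $G(x)=\inf_{x'}(G(x')+\operatorname{Lip}(G)|x-x'|)$. This preserves bounded complexity and any translation invariance.

For the rest of this section, $Z$ is flat over $V$, $\dim V=m$, and $Z$ has complexity at most $D$. Let $\mathcal N$ be the set of points of $Q$ within distance $Dr^{1/2}$ of $Z$.

**Steep indices.** Start with $V'=V$. For $j=1,\dots,k$ in turn, adjoin $e_j$ to $V'$ if $\operatorname{dist}(e_j,V')>\gamma$. Let $J$ be the set of adjoined indices. At the end, all of $e_1,\dots,e_k$ are within $\gamma$ of $V'$. Hence
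$$m':=\dim V'=m+|J|\ge k.$$
For $j\in J$, the directions $v(\xi)$ make an angle $\gtrsim\gamma$ with every chord of $Z$. Therefore
$$\operatorname{diam}(T\cap\mathcal N)\lesssim_Dr^{1/2}\quad\text{for every tube $T$ of type $j\in J$ and scale at most $r$.}\tag{2}$$

Put $Y=V'^\perp$. If $z$ is a chord of $Z$ and $z'\in\operatorname{span}(e_j:j\in J)$, then $|z+z'|\gtrsim_\gamma|z|$ and $|\pi_Y(z+z')|\le\gamma'|z|$. So $Z+\operatorname{span}(e_j:j\in J)$ lies in the graph of a $\gamma$-Lipschitz map $G:V'\to Y$. Set $\psi=\pi_Y-G\circ\pi_{V'}$. This map has complexity $O_D(1)$ and satisfies
$$\operatorname{Lip}(\psi-\pi_Y)\le\gamma,\qquad|\psi|\lesssim_Dr^{1/2}\text{ on }\mathcal N,\qquad\psi(x+te_j)=\psi(x)\text{ for }j\in J.\tag{3}$$

The space $Y$ is $O(\gamma)$-close to a subspace of $Y_0$ of codimension $m'-k$. By eigenvalue interlacing, each $\pi_YH_j|_Y$ has at least $c$ eigenvalues of modulus $\gtrsim1$, uniformly in small $\gamma$, where
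$$c=\max(0,\,d+k-2m')\ \text{ under (N)},\qquad c=d-m'\ \text{ under (D)}.\tag{4}$$

**Tangency.** Let $T^*$ be the $10d\,r^{1/2}$-neighbourhood of the axis of $T$. Let $Q'$ be a dyadic subcube of $Q$ of side $r/\lambda\ge r^{1/2}$. Call $T$ *tangent in $Q'$* if
$$|D\psi(x)v_T|\le\lambda r^{-1/2}\quad\text{at all points $x\in T^*\cap9Q'$ where $\psi$ is differentiable.}$$
The next lemma is a version of [G3, Lemma 5.7].

**Lemma 3.** *For given $T$ and $\lambda$, there are only $O_D(1)$ cubes $Q'$ such that $T$ meets $Q'\cap\mathcal N$ and is not tangent in $Q'$.*

*Proof.* Parametrize the axis as $z(t)$, where $t=x_j$. Let $I=\{t:|\psi(z(t))|\le C_Dr^{1/2}\}$. This contains all times at which $T$ meets $\mathcal N$. Let $B$ be the set of $t\in I$ for which the tangency inequality fails at some $x(t)\in T^*\cap\{x_j=t\}$. Both sets are unions of $O_D(1)$ intervals and points.

Choose $x(t)$ semialgebraically. On $B$, the coordinates of $x(t)-z(t)$ and $\psi(x(t))$ are $O_D(r^{1/2})$ and have $O_D(1)$ intervals of monotonicity. By the chain rule,
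$$\lambda r^{-1/2}|B|\le\int_B|D\psi(x(t))v_T|\,dt\lesssim\int_B\big(|(\psi\circ x)'|+|(x-z)'|\big)\,dt\lesssim_Dr^{1/2}.$$
So $B\cup\partial I$ is covered by $O_D(1)$ intervals of length $r/\lambda$. For each cube $Q'$ in the statement, the time interval of $9Q'$ meets $B\cup\partial I$. ∎

**Layers.** Let $K\ge\lambda^2$ be large, and let $r$ be large in terms of $K$. Put $\rho=r/K$ and $h=\rho^{1/2}$. Tile $Y$ by cubes of side $h$. Their preimages under $\psi$ are called *layers*.

**Lemma 4.** *Let $Q'$ be a dyadic subcube of side $\rho$. Let $U=\sum u_T$ be a sum of packets at scale $r$, of order $50d$ and total weight $\mu$. Suppose each $T$ is tangent in an ancestor of $Q'$ of side at least $r/\lambda$. Then for each layer $\mathcal L$ there is a wave $u_{\mathcal L}$ of radius $\delta'+\rho^{-1/3}$ dominating $U$ on $Q'\cap\mathcal L$, with*
$$\sum_{\mathcal L}M(u_{\mathcal L})\lesssim\mu,\qquad M(u_{\mathcal L})\lesssim_\lambda K^{-c/2}\mu.$$

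*Proof.* Group the packets according to the point $\omega\in h^{-1}\mathbb Z^n$ nearest to $\xi_T$, so that $U=\sum U_\omega$. On $Q'$, cut $U_\omega$ with a partition of unity adapted to the tubes $T'$ of scale $\rho$ and frequency $\omega$. Discard those $T'$ which miss $Q'\cap\operatorname{supp}U_\omega$. By Sobolev embedding, the pieces are packets of order $20d$ with weights
$$\mu_{T'}\lesssim\rho^{-1}\sum_{|\alpha|\le21d}\int_{T'}|\mathcal D^\alpha U_\omega|^2.$$
Here the operators $\mathcal D$ are $\rho\,v(\omega)\cdot\nabla$ and $h\partial_i$ for $i\ne j$, conjugated by $e^{ix\cdot\zeta(\omega)}$. Since $|\xi_T-\omega|\lesssim1/h$, each $\mathcal D^\alpha u_T$ is again a packet on $T$, of weight $O(\mu_T)$.

Each retained $T'$ lies in $4Q'\cap T^*$ for some $T$ in its group. By tangency, $\psi$ varies on $T'$ by $O(h+\rho\lambda r^{-1/2})=O(h)$. So if $T'$ meets $\mathcal L$, it lies in the preimage $\mathcal L^*$ of a fixed dilate of the cube defining $\mathcal L$. Lemma 2(ii) at scale $\rho$ gives $u_{\mathcal L}$ with
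$$M(u_{\mathcal L})\lesssim\rho^{-1}\sum_{\omega,\alpha}\int_{4Q'\cap\mathcal L^*}|\mathcal D^\alpha U_\omega|^2.\tag{5}$$

Tile $4Q'$ by cubes $\Delta$ of side $r^{1/2}$. Let $\mu_\omega(\Delta)$ be the weight of the tubes of group $\omega$ meeting $2\Delta$. Then $\sum_{\omega,\Delta}\mu_\omega(\Delta)\lesssim\rho r^{-1/2}\mu$. The first assertion follows from (5), Lemma 2(iii) and the bounded overlap of the sets $\mathcal L^*$.

For the second assertion it suffices to prove
$$\int_{\Delta\cap\mathcal L^*}|\mathcal D^\alpha U_\omega|^2\lesssim_\lambda K^{-c/2}r^{1/2}\mu_\omega(\Delta).\tag{6}$$
Let $L=D\psi(x)$ at a point of differentiability $x\in\Delta$, and let $H=D^2\varphi_j(\omega)$. Every relevant tube satisfies $|Lv_T|\le\lambda r^{-1/2}$. By Taylor's formula, any two of them satisfy
$$|LH(\zeta_{T_1}-\zeta_{T_2})|\lesssim\lambda r^{-1/2}+\rho^{-1}\lesssim\lambda r^{-1/2}.$$
Let $Y_1\subset Y$ be spanned by $c$ eigenvectors from (4), and put $W=HL^*Y_1$. For $y\in Y_1$ and $w=HL^*y$, we have $|\pi_Yw|\gtrsim|y|\gtrsim|w|$. This has two consequences.

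- By (3), each coset of the $c$-dimensional space $W$ meets $\mathcal L^*$ in a set of diameter $O(h)$.
- The projections $\pi_W\zeta_T$ lie in one ball of radius $O(\lambda r^{-1/2})$.

Modulate to move this ball to the origin, and apply Sobolev embedding at scale $r^{1/2}$ to $\chi_\Delta\mathcal D^\alpha U_\omega$ on each coset of $W$. Lemma 2(iii) bounds the required derivatives. We gain the factor $(h/r^{1/2})^c=K^{-c/2}$, which proves (6). ∎

## 4. A lossless estimate on slabs

The next lemma uses the heat flow method of [BCT], with a correction factor that makes the flow monotone below the critical exponent.

**Lemma 5.** *Partition $\{1,\dots,d\}$ into nonempty sets $A_1,\dots,A_k$. Given $B$, there is $\nu>0$ with the following property. Let $g_j:\mathbb R^{A_j^c}\to\mathbb R^{A_j}$ satisfy $|Dg_j(0)|\le\nu$ and $\|g_j\|_{C^{10d}(|\xi|\le2\nu)}\le B$. Put*
$$U_j(x)=\int_{|\xi|\le\nu}e^{i(x_{A_j^c}\cdot\xi+x_{A_j}\cdot g_j(\xi))}f_j(\xi)\,d\xi.$$
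*Then for every cube $\Delta$ of side $\ell$,*
$$\int_\Delta\prod_j|U_j|^{2b}\lesssim\ell^{d-(k-1)db}\prod_j\|f_j\|_2^{2b}.$$

*Proof.* Assume all $f_j\ne0$. For $i\in A_j$, write
$$g_{j,i}(\xi)-g_{j,i}(\xi')=(\xi-\xi')\cdot\sigma_i(\xi,\xi'),$$
where $\sigma_i$ is the average of $\nabla g_{j,i}$ over the segment from $\xi'$ to $\xi$. Then $\partial_i|U_j|^2+\operatorname{div}\mathcal C_i=0$, where $\mathcal C_i$ is the real sesquilinear expression in $U_j$ with symbol $-\sigma_i$.

After a smooth cutoff at scale $\nu$, this symbol satisfies $|\partial^\alpha\sigma_i|\lesssim_B\nu^{1-|\alpha|}$. Let $\phi_j$ be the probability density on $\mathbb R^{A_j^c}$ proportional to $\langle\nu x\rangle^{-d-1}$. The resulting kernel bound and Cauchy–Schwarz give $|\mathcal C_i|\lesssim_B\nu\,\phi_j*|U_j|^2$. We also have $\phi_j*\phi_j\lesssim\phi_j$, and $|U_j|^2\lesssim\phi_j*|U_j|^2$ by the frequency support.

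Let $\mathcal H_\tau$ be the heat semigroup on $\mathbb R^d$. Define $\varrho_j>0$ and vector fields $w_i$ by
$$\varrho_j=\mathcal H_\tau(\phi_j*|U_j|^2),\qquad\varrho_jw_i=\mathcal H_\tau(\phi_j*\mathcal C_i)\quad(i\in A_j).$$
Then $w=(w_1,\dots,w_d)$ satisfies $|w|\le\nu':=C_B\nu$. Put $\alpha_j=\nabla\log\varrho_j$ and $\alpha=(\alpha_1,\dots,\alpha_k)$. The conservation law becomes
$$\alpha_{j,i}=-\operatorname{div}w_i-w_i\cdot\alpha_j\qquad(i\in A_j).\tag{7}$$

Write $\Box=\partial_\tau-\sum\partial_i^2$ and $G=\prod\varrho_j^b$. Then
$$\frac{\Box G}{G}=b\sum_j|\alpha_j|^2-b^2\Big|\sum_j\alpha_j\Big|^2\ge c_0|\alpha|^2-C|\nabla w|^2,$$
with $c_0>0$ and $C$ depending only on $b$ and $d$, once $\nu$ is small. Indeed, in each coordinate $i$ one summand is controlled by (7). Apply Cauchy–Schwarz to the other $k-1$ summands and use $(k-1)b<1$.

Now put $\Phi=2-|w|^2/\nu'\in[1,2]$. Since $\Box w_i=2(\alpha_j\cdot\nabla)w_i$ for $i\in A_j$, we have
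$$\Box\Phi\ge\frac2{\nu'}|\nabla w|^2-4|\alpha||\nabla w|,\qquad|\nabla\Phi|\le2|\nabla w|.$$
Therefore, for small $\nu$,
$$\Box(G\Phi)\ge G\Big(c_0|\alpha|^2+\big(\tfrac2{\nu'}-2C\big)|\nabla w|^2-C'|\alpha||\nabla w|\Big)\ge0.$$
The function $G\Phi$ is bounded, so the maximum principle gives $\mathcal H_\tau(G(\cdot,0))\le2G(\cdot,\tau)$. Evaluate this at the centre of $\Delta$ with $\tau=\ell^2$. The lemma follows because $\varrho_j(\cdot,\ell^2)\lesssim\ell^{-|A_j^c|}\|f_j\|_2^2$ and $\sum|A_j^c|=(k-1)d$. ∎

A *slab* of scale $\rho\ge1$ is a set $\Sigma=Q\cap\{|\psi|\le\rho^{1/2}\}$, where $Q$ is a cube of side $\rho$ and $\psi:\mathbb R^d\to Y_0$ is any map with $\operatorname{Lip}(\psi-\pi_{Y_0})\le\eta$. Its volume is $O(\rho^s)$.

**Lemma 6.** *Let $u_1,\dots,u_k$ be waves of mass one, decomposed into packets on a cube $Q$ whose side $r$ is a large power of $4$. Fix $j_0$, and put $U_j=u_j$ for $j\ne j_0$. Suppose that on each dyadic subcube $\Delta$ of side $r^{1/2}$, the function $U_{j_0}$ is a sum of packets of $u_{j_0}$ with $|L_\Delta v_T|\le\lambda r^{-1/2}$. Here $L_\Delta:\mathbb R^d\to Y_0$ is linear and $\|L_\Delta-\pi_{Y_0}\|\le\eta$. Then for every slab $\Sigma\subset Q$ of scale $r$,*
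$$\int_\Sigma\prod_j|U_j|^{2b}\lesssim_\lambda r^{s(1-b/q)}.$$

*Proof.* Take $j_0=1$ and $\ell=r^{1/2}$. Write $\zeta'=(\zeta_2,\dots,\zeta_k)$ and $\zeta''=\pi_{Y_0}\zeta$. Fix a cube $\Delta$ on which $U_1\neq0$.

The derivative of $\xi\mapsto L_\Delta v(\xi)$ along $Y_0$ is within $O(\eta+|\xi|)$ of the invertible map $-\pi_{Y_0}H_1|_{Y_0}$. By the implicit function theorem, the set $\Gamma=\{\zeta(\xi):L_\Delta v(\xi)=0\}$ is, near the origin, a graph over a fixed ball in $\zeta'$, with uniform derivative bounds. The relevant $\zeta_T$ lie within $O(\lambda/\ell)$ of $\Gamma$. The tangent space of $\Gamma$ at $\zeta'=0$ is $O(\eta)$-close to a fixed subspace $\{\zeta_1=0,\ \zeta''=A\zeta'\}$.

By Lemma 2(iii) and Lemma 1 with $l=d-k+1$, the function $U_1$ is dominated on $\Delta$ by an extension from $\Gamma\cap\{|\zeta'|\le3\delta\}$. Its data have squared norm $O_\lambda(\ell^{-(d-k)}\mu_1(\Delta))$. For $j\ge2$, Lemma 2(ii) dominates $U_j$ on $\Delta$ by an extension from $S_j$ of mass $O(\mu_j(\Delta))$.

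The fixed shear $\zeta''\mapsto\zeta''-A\zeta'$ makes $\Gamma$ nearly horizontal and preserves the hyperplanes $\{\zeta_j=0\}$ for $j\le k$. So Lemma 5 applies, with $A_1=\{1,k+1,\dots,d\}$ and $A_j=\{j\}$ otherwise. It gives
$$\int_\Delta\prod_j|U_j|^{2b}\lesssim_\lambda\ell^{d-k(d-1)b}\prod_j\mu_j(\Delta)^b.$$

Project onto the first $k$ coordinates. The $O(\ell^k)$ cubes $\Delta$ meeting $\Sigma$ have boundedly overlapping projections. Hence (III) gives $\sum_\Delta\prod_j\mu_j(\Delta)^{1/(k-1)}\lesssim1$. By Hölder's inequality, $\sum_\Delta\prod_j\mu_j(\Delta)^b\lesssim\ell^{k(1-(k-1)b)}$. The total exponent of $\ell$ is $d+k-kb(d+k-2)=2s(1-b/q)$. ∎

## 5. The induction

The gain from one partitioning step will be $K^{\beta(a)}$, where
$$\beta(a)=(k-|J|)a-(ka-1)(m+c/2).$$
Since $kq-1=1/(s-1)$ and $m'=m+|J|$, we have
$$(s-1)\beta(q)=\Big(s-m'-\frac c2\Big)-|J|\Big(\frac sk-1\Big).$$
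By (4), $\beta(q)\le0$ under (N). Under (D), the first bracket equals $(k-m')/2$. Thus $\beta(q)<0$ under (D), except in the *critical case* $m=k$, $J=\emptyset$.

For part (a), put $a=q$ and $\Theta(X)=1$.

For part (b), fix $a\in(1/k,q)$ so close to $q$ that $\beta(a)\le0$ in all noncritical cases. Put $\theta=1-a/q$ and $\kappa=1-a/b$, so that $0<\theta<\kappa<1$. Define
$$\Theta(X)=\sup_\Sigma\ \rho^{s\theta-\varepsilon}\Big(\frac{|X\cap\Sigma|}{\rho^s}\Big)^\kappa,$$
where $\Sigma$ ranges over all slabs and $\rho$ is the scale of $\Sigma$.

**Proposition 7.** *In either setting, for each $\varepsilon>0$ there are $\delta>0$ and $C$ such that*
$$\int_{X\cap Q}\prod_j|u_j|^{2a}\le Cr^\varepsilon\,\Theta(X)\prod_jM(u_j)^a$$
*for all bounded measurable $X$, all cubes $Q$ of side $r\ge1$, and all waves of radius $\delta$.*

Together with (IV), this proves part (a) of the Theorem.

*Proof.* Fix $X$. All constants will be independent of $X$. Write $F=\prod|u_j|^{2a}$, and restrict $r$ to powers of $4$.

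Let $\mathcal A(r)$ be the supremum of $\int_{X\cap Q}F$ over cubes of side $r$ and waves of mass one and radius $\delta+\min(\delta,r^{-1/4})$. Put
$$\mathcal B(r)=\max_{r'<r}r'^{-\varepsilon}\mathcal A(r').$$
For bounded $r$ we have $\mathcal A(r)\lesssim\Theta(X)$, since $F\lesssim1$ and a unit cube is covered by $O(1)$ slabs of scale one.

**Claim($m$).** For all $D\ge1$ and $\omega>0$, and all $\delta$ small in terms of $D,\omega,\varepsilon$, there are $C$ and $r_1$ with the following property. If $r\ge r_1$, and $Z$ is semialgebraic of dimension at most $m$ and complexity at most $D$, then
$$\int_{X\cap\mathcal N}F\le r^\varepsilon\big(\omega\mathcal B(r)+C\Theta(X)\big),\qquad\mathcal N=\{x\in Q:\operatorname{dist}(x,Z)\le Dr^{1/2}\},$$
for all cubes and waves in the definition of $\mathcal A(r)$.

Claim($d$) with $Z=\mathbb R^d$ and $\omega=1/2$ proves the Proposition, by induction on $r$. Claim($-1$) is trivial. Assume Claim($m-1$). Since $\omega$ is arbitrary, we may suppose that $Z$ is flat over an $m$-dimensional $V$, and we may divide $X\cap\mathcal N$ into $O(1)$ classes. We use the notation of Section 3.

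*Step 1: selecting a scale.* Choose powers of four $\lambda_1\ll\dots\ll\lambda_{k+1}$, each large in terms of $D,\omega,\varepsilon$ and its predecessors. Then take $\delta\le\lambda_{k+1}^{-1}$. The margin in the radius absorbs all frequency enlargements below, because $r^{-1/4}+r^{-1/3}+\rho^{-1/3}\le\rho^{-1/4}$ for $\rho=r/\lambda_i$ and large $r$.

Decompose each $u_j$ into packets on $Q$. On each dyadic cube of side $r/\lambda_i$, let $u_j^i$ be the sum of the packets tangent in that cube. Let $i_j(x)$ be the least $i$ such that $|u_j(x)|\le2|u_j^i(x)|$, or $\infty$ if there is none. Note that
$$|u_j(x)|\le2|u_j(x)-u_j^i(x)|\qquad\text{if }i<i_j(x).$$

Fix a class $X'\subset X\cap\mathcal N$ on which $(i_1,\dots,i_k)$ is constant, and put $I=\int_{X'}F$. Let $i\le k+1$ be the least positive integer not among the $i_j$. Put $K=\lambda_i$ and $\rho=r/K$, and let $Q'$ range over the dyadic subcubes of side $\rho$.

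If $i_j>i$, Lemmas 2(ii) and 3 give waves $u_{j,Q'}$ dominating $u_j$ on $X'\cap Q'$, with
$$\sum_{Q'}M(u_{j,Q'})\lesssim_D1.\tag{8}$$
If $i=1$, this holds for every $j$. Since $ka\ge1$, Hölder's inequality then gives $I\lesssim_D\mathcal A(\rho)\le\lambda_1^{-\varepsilon}r^\varepsilon\mathcal B(r)$, which suffices.

From now on $i\ge2$. Thus some index $j_0$ has $i_{j_0}=1$.

*Step 2: the critical case of part (b).* Here $Y$ is $O(\gamma)$-close to $Y_0$. So $\mathcal N$ is covered by $O_D(1)$ slabs $\Sigma$ of scale $r$, defined by subtracting constants from $\pi_{Y_0}\psi$. Apply Lemma 6 with $U_{j_0}=u_{j_0}^1$, taking $L_\Delta=\pi_{Y_0}D\psi$ at a point of $\Delta$. Hölder's inequality gives
$$\int_{X'\cap\Sigma}F\lesssim_{\lambda_1}|X\cap\Sigma|^{1-a/b}\,r^{s(a/b-a/q)}\le r^\varepsilon\Theta(X).$$
This suffices. In all remaining cases, $\beta(a)\le0$.

*Step 3: partitioning.* Apply (I) with degree $K$ to the pushforward of $1_{X'}F\,dx$ under $\pi_V$. If $m=0$, take $P=1$. The *wall* is the set of $x\in\mathcal N$ such that $\pi_Vx$ is within $10d\,r^{1/2}$ of $\{P=0\}$.

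Extend $Z$ to a Lipschitz graph over $V$, and let $Z'$ be the part of this graph above $\{P=0\}$. It has dimension at most $m-1$ and complexity $O_{D,K}(1)$. The wall lies within $O_D(r^{1/2})$ of $Z'$. If the wall carries half of $I$, we conclude by Claim($m-1$), decreasing $\delta$ if necessary.

Otherwise, divide the rest of $\mathcal N$ into *cells* $O$, according to the component of $\{P\ne0\}$ containing $\pi_Vx$. Distinct cells are at least $r^{1/2}$ apart. With $I_O=\int_{X'\cap O}F$, we have
$$I\le2\sum_OI_O,\qquad I_O\lesssim K^{-m}I.\tag{9}$$
A *piece* is a set $\Pi=O\cap Q'\cap\mathcal L$, where $\mathcal L$ is a layer of thickness $h=\rho^{1/2}$.

*Step 4: counting mass.* In Steps 4 and 5, implicit constants may depend on $D$ and $\lambda_{i-1}$, but not on $K$ or $\delta$. We construct waves $u_{j,\Pi}$ dominating $u_j$ on $X'\cap\Pi$, and numbers $M_{j,O}$, such that
$$\sum_{\Pi\subset O}M(u_{j,\Pi})\lesssim M_{j,O},\qquad\sum_OM_{j,O}\lesssim\begin{cases}K,&j\notin J,\\1,&j\in J,\end{cases}\tag{10}$$
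and
$$M(u_{j_0,\Pi})\lesssim K^{-c/2}M_{j_0,O}\qquad\text{for }\Pi\subset O.\tag{11}$$

Suppose first that $i_j<i$, as is the case for $j_0$. For each pair $(O,Q')$, apply Lemma 4 to the packets of $u_j^{i_j}|_{Q'}$ whose tubes meet $O\cap Q'$. Let $M_{j,O}$ be their total weight, summed over $Q'$. This gives (11) and the first part of (10).

If a tube meets $O$ at time $t$, then its axis at time $t$ projects into the corresponding component of $\{P\neq0\}$. The zeros of $P\circ\pi_V$ cut such an axis into at most $K+1$ intervals. After further cuts at spacing $\rho$, there are $O(K)$ intervals, and each accounts for $O(1)$ pairs $(O,Q')$. If $j\in J$, then (2) and the separation of the cells leave only $O(1)$ pairs. This proves the second part of (10).

Suppose next that $i_j>i$. Decompose $u_{j,Q'}$ into packets at scale $\rho$ on $Q'$. Use Lemma 2(ii) to dominate the sum of those meeting $\Pi$, and put $M_{j,O}=\sum_{\Pi\subset O}M(u_{j,\Pi})$. By (8), it remains to count the pieces in $Q'$ met by one such tube $T'$.

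Only the part of its axis where $|\psi|\lesssim r^{1/2}$ matters. Each coordinate of $\psi$ has $O(1)$ intervals of monotonicity along the axis. So this part splits into $O(r^{1/2}/h)=O(K^{1/2})$ intervals on which $\psi$ varies by at most $h$. Cutting also at the zeros of $P\circ\pi_V$ produces $O(K+K^{1/2})$ intervals. Each accounts for one cell and $O(1)$ layers. Hence $T'$ meets $O(K)$ pieces.

If $j\in J$, then $T'$ meets $O(1)$ cells by (2). By (2) and the invariance in (3), $\psi$ varies on $T'\cap\mathcal N$ by $O(h+\delta r^{1/2})=O(h)$. So $T'$ meets $O(1)$ pieces. This completes the proof of (10).

*Step 5: summation.* Write the exponent $a$ of the $j_0$th factor as $(ka-1)+(1-(k-1)a)$. Use (11) on the first part, and Hölder's inequality and (10) on everything else. This gives
$$I_O\le\mathcal A(\rho)\sum_{\Pi\subset O}\prod_jM(u_{j,\Pi})^a\lesssim\mathcal A(\rho)K^{-c(ka-1)/2}\prod_jM_{j,O}^a.$$
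Take a geometric mean of this bound and (9):
$$I\lesssim(K^{-m}I)^{1-\frac1{ka}}\big(\mathcal A(\rho)K^{-c(ka-1)/2}\big)^{\frac1{ka}}\sum_O\prod_jM_{j,O}^{1/k}.$$
The last sum is $O(K^{(k-|J|)/k})$ by (10). Rearranging,
$$I\lesssim K^{\beta(a)}\mathcal A(r/K)\le K^{-\varepsilon}r^\varepsilon\mathcal B(r).$$
Since $K=\lambda_i$ is large in terms of $D$, $\omega$, $\varepsilon$ and $\lambda_{i-1}$, this proves Claim($m$). ∎

## 6. Orthogonality of slabs

From now on assume (D). Let $\phi$ be a smooth cutoff supported in $|\xi|\le\delta$ and equal to $1$ on $|\xi|\le\delta/2$, with $0\le\phi\le1$. Let $\mathcal E_jf$ be the scalar wave of type $j$ with data $\phi f$. Implicit constants may now depend on $\delta$.

For slabs $\Sigma,\Sigma'$ of scales $\rho\ge\rho'$, define their *separation* by
$$\operatorname{sep}(\Sigma,\Sigma')=\frac{\rho+\operatorname{dist}(\Sigma,\Sigma')}{\rho'}.$$

**Lemma 8.** $\ \|1_\Sigma\mathcal E_j\mathcal E_j^*1_{\Sigma'}\|_{L^2\to L^2}\lesssim(\rho\rho')^{1/2}\operatorname{sep}(\Sigma,\Sigma')^{-1/64}$.

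*Proof.* We first work in $\mathbb R^n=e_j^\perp$. Put $w=H_je_d$. By (D), $w\cdot e_d\ne0$. Let $\psi,\psi'$ be real functions that differ from $x_d$ by $\eta$-Lipschitz functions.

*Step 1: an uncertainty principle.* Suppose that $\Psi(\xi)-w\cdot\xi$ is $O(\eta)$-Lipschitz on $\operatorname{supp}\hat g$, and that $|\Psi|\le\sigma$ there. We claim that
$$\int_{|\psi|\le h}|g|^2\lesssim(h\sigma)^{1/4}\|g\|_2^2.\tag{12}$$
We gain a fixed factor at each scale, in the spirit of [BD].

Let $I(h)=\int\langle\psi/h\rangle^{-1/2}|g|^2$, and suppose $h\sigma\le\eta$. Take a smooth partition $\sum\chi_\omega^2=1$ into frequency cubes of side $\sim1/h$, and put $\hat g_\omega=\chi_\omega\hat g$. For any weight with $W(x)\le2\langle(x-x')/h\rangle W(x')$, local orthogonality gives
$$\int W|g|^2\sim\sum_\omega\int W|g_\omega|^2,$$
with constants depending only on $n$. One direction follows from Bessel's inequality, which bounds $\sum|g_\omega|^2$ by a rapidly decaying average of $|g|^2$ at scale $h$. The other follows by duality, using the weight $1/W$.

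On $\operatorname{supp}\hat g_\omega$, the function $w\cdot\xi$ varies by $O(\eta/h)$. So on each line parallel to $w$, $|g_\omega|^2$ is bounded by a rapidly decaying average of itself at scale $h/\eta$. The function $\psi$ is bi-Lipschitz on these lines. Hence the corresponding average of $\langle\psi/h\rangle^{-1/2}$ is $O(\eta^{1/2}\langle\eta\psi/h\rangle^{-1/2})$. Using local orthogonality twice, we get
$$I(h)\le C\eta^{1/2}I(h/\eta)\le\eta^{1/4}I(h/\eta),$$
since $C$ is independent of $\eta$ and $\delta$. Iteration gives (12).

*Step 2: fixed times.* Let $P_t$ be the Fourier multiplier $\phi^2e^{it\varphi_j}$. For $h,h'\ge1$ we claim that
$$\|1_{|\psi|\le h}\,P_t\,1_{|\psi'|\le h'}\|^2\lesssim(hh'/|t|)^{1/16}.\tag{13}$$
By taking adjoints we may assume $h\le h'$. We may also assume that $hh'/|t|$ is small. Put $h''=\max(h',|t|^{1/2})$ and $\ell=|t|/h''$. Then $\ell\le h''$ and $h/\ell\le(hh'/|t|)^{1/2}$. In particular, we may assume $\ell\ge1/\delta$.

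Let $f$ be supported in $\{|\psi'|\le h''\}$. Take $\chi$ with $\|\chi\|_2=1$ and $\hat\chi$ smooth and supported in the unit ball. Put
$$g_z(x)=\ell^{-n/2}\chi\Big(\frac{x-z}\ell\Big)P_tf(x),\qquad\Psi_z(\xi)=t^{-1}\psi'(z+t\nabla\varphi_j(\xi)).$$
We show that
$$\iint\langle\ell\Psi_z(\xi)\rangle^2|\hat g_z(\xi)|^2\,d\xi\,dz\lesssim\|f\|_2^2.\tag{14}$$
Split $f=\sum f_y$ over cubes of side $h''$ with centres $y$. Only centres with $|\psi'(y)|\lesssim h''$ occur. Up to a factor of constant modulus, the contribution $G_y(z,\xi)$ of $f_y$ to $\hat g_z(\xi)$ is
$$\int e^{i\omega\cdot(z+t\nabla\varphi_j(\xi)-y)}\Big[\ell^{n/2}\hat\chi(\ell(\xi-\omega))\,e^{it(\varphi_j(\omega)-\omega\cdot\nabla\varphi_j(\xi))}\phi(\omega)^2e^{iy\cdot\omega}\hat f_y(\omega)\Big]d\omega.$$
Each $\omega$-derivative of the bracket costs $O(h'')$ in $L^2(d\omega\,d\xi)$. Plancherel in $z$ therefore gives
$$\iint\Big\langle\frac{z+t\nabla\varphi_j(\xi)-y}{h''}\Big\rangle^{n+3}|G_y|^2\,d\xi\,dz\lesssim\|f_y\|_2^2.$$
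The weight here, before taking the power, is $\gtrsim\langle\ell\Psi_z(\xi)\rangle$. Cauchy–Schwarz in $y$ gives (14).

Split $\hat g_z$ at $|\Psi_z|=(h\ell)^{-1/2}$. Apply (12) to the inner part and (14) to the outer part, and integrate in $z$. We obtain $\int_{|\psi|\le h}|P_tf|^2\lesssim(h/\ell)^{1/8}\|f\|_2^2$. This proves (13).

*Step 3: integration in time.* In the variable $t=x_j$, the operator $\mathcal E_j\mathcal E_j^*$ has kernel $P_{t-t'}$. Let $I,I'$ be the time intervals of the cubes defining the two slabs. By (13), the squared norm in the lemma is at most
$$C\int_I\int_{I'}\Big(\frac{\sqrt{\rho\rho'}}{|t-t'|}\Big)^{1/16}dt'\,dt\lesssim\rho\rho'\Big(\frac{\rho'}{\rho+\operatorname{dist}(I,I')}\Big)^{1/32}.$$
This suffices unless $\operatorname{dist}(\Sigma,\Sigma')\gg\rho+\operatorname{dist}(I,I')$. In that case the kernel is $O(\operatorname{dist}(\Sigma,\Sigma')^{-10d})$ on $\Sigma\times\Sigma'$, by nonstationary phase, and the lemma follows again. ∎

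## 7. The endpoint

Write $G_f=\prod_j|\mathcal E_jf_j|^{2/k}$. For a bounded measurable set $X$, define
$$\|X\|=\sup\Big\{\int_XG_f:\ \|f_j\|_2\le1\Big\}.$$
This quantity is monotone and subadditive in $X$. If $X$ lies in a cube of side $\rho$, then $\int_X|\mathcal E_jf|^2\le\rho\|f\|_2^2$, and so $\|X\|\le\rho$. Put $C_1=64(12k+8)$.

**Lemma 9.** *Let $L$ be large. Suppose we have at most $L$ sets $X_i$, each covered by at most $L$ slabs of scale at most $LR_i$. Suppose that slabs belonging to different $i$ have separation at least $L^{C_1}$. Then for $\|f_j\|_2\le1$,*
$$\sum_i\frac1{R_i}\int_{X_i}G_f\le\Big(1+\frac1L\Big)\max_i\frac{\|X_i\|}{R_i}+\frac1L.$$

*Proof.* Fix $j$, and put $T_i=R_i^{-1}\mathcal E_j^*1_{X_i}\mathcal E_j$. Then $0\le T_i\le L^2$. Lemma 8 gives $\|T_iT_l\|\lesssim L^{5-C_1/64}$ for $i\ne l$.

Let $P_i$ be the spectral projection of $T_i$ onto $(L^{-6k},\infty)$. Then $\|P_iP_l\|\le L^{12k}\|T_iT_l\|\le L^{-2}$. Schur's test gives $\|\sum P_i\|\le1+1/L$. So the functions $f_{j,i}=P_if_j$ satisfy
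$$\sum_i\|f_{j,i}\|_2^2\le1+\frac1L,\qquad\int_{X_i}|\mathcal E_j(f_j-f_{j,i})|^2\le L^{-6k}R_i.$$
Since $2/k\le1$, the function $|\cdot|^{2/k}$ is subadditive. Expanding the product and using Hölder's inequality,
$$\int_{X_i}G_f\le\|X_i\|\prod_j\|f_{j,i}\|_2^{2/k}+2^kL^{-4}R_i.$$
Divide by $R_i$, sum over $i$, and apply Hölder's inequality once more. ∎

Let $R\ge1$ and $|X|\le R^s$. Call $X$ *$L$-diffuse* if $|X\cap\Sigma|<R^s/L$ for every slab of scale at most $LR$. Subsets of an $L$-diffuse set are $L$-diffuse. Removing violating slabs one at a time, and using $|\Sigma|\lesssim\rho^s$, gives the following for large $L$.

**(∗)** *Every $X$ with $|X|\le R^s$ is the union of an $L$-diffuse set and a set covered by at most $L$ slabs with scales in $[R/L,LR]$.*

Suppose that $X$ is $L$-diffuse and $\varepsilon\le\theta/2$. We estimate $\Theta(X)$. For slabs with $\rho>LR$, use $|X\cap\Sigma|\le R^s$ and $\kappa>\theta$. For the other slabs, lower the exponent $\kappa$ to $\theta-\varepsilon/s$, which is allowed because $|X\cap\Sigma|\lesssim\rho^s$. This gives
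$$\Theta(X)\lesssim R^{s\theta-\varepsilon}L^{-\min(\theta/2,\,\kappa-\theta)}.$$
If in addition $X$ lies in a cube of side $KR$ with $K\ge1$, then Proposition 7 and Hölder's inequality give
$$\|X\|\lesssim|X|^{1-\frac1{ka}}\big((KR)^\varepsilon\Theta(X)\big)^{\frac1{ka}}\lesssim K^\varepsilon L^{-\sigma}R.\tag{15}$$
Here $\sigma=\min(\theta/2,\kappa-\theta)/(ka)\in(0,1)$ does not depend on $\varepsilon$. The power of $R$ is $s(1-1/(kq))=1$.

We now fix $c_1=1/(2C_1+10)$ and $\varepsilon=c_1\sigma/2$. This fixes $\delta$.

**Lemma 10.** *If $R\ge1$ and $|X|\le R^s$, then $\|X\|\lesssim R$. If $X$ is also $L$-diffuse, then $\|X\|\lesssim L^{-\sigma'}R$, where $\sigma'=\varepsilon\sigma/2$.*

*Proof.* Let $\Lambda(K)$ be the supremum of $\|X\cap Q\|/R$ over cubes $Q$ of side $KR$. For large $K$, apply (∗) to $X\cap Q$ with parameter $L_1=K^{c_1}$. By (15), the diffuse part contributes $O(K^{-\varepsilon})$ to $\Lambda(K)$.

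Join two of the slabs if their distance is at most $L_1^{C_1+1}R$. Each connected cluster has diameter $O(L_1^{C_1+2}R)$, so it lies in a cube of side $K^{1/2}R$. Slabs in different clusters have separation at least $L_1^{C_1}$. Lemma 9, with all $R_i=R$, gives
$$\Lambda(K)\le(1+K^{-c_1})\Lambda(K^{1/2})+CK^{-\varepsilon}.$$
Apply this along the sequence $K^2,K^4,K^8,\dots$. The resulting products and sums converge. Since $X$ is bounded, we conclude that
$$\|X\|/R\lesssim\Lambda(K)+K^{-\varepsilon}\qquad\text{for every }K\ge K_0,$$
where $K_0$ is a constant. The first assertion follows from $\Lambda(K_0)\le K_0$. For the second, we may assume $L$ is large. Take $K=L^{\sigma/2}$ and bound $\Lambda(K)$ by (15). ∎

**Proof of Theorem (b).** Let $\|f_j\|_2\le1$. Take $N$ distinct integers $i\ge0$, and for each a bounded set $X_i$ with $|X_i|\le2^{is}$. We claim that
$$\sum_i2^{-i}\int_{X_i}G_f\lesssim\log(2N).\tag{16}$$
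Apply (∗) to each $X_i$, with $R_i=2^i$ and $L=CN^{1/\sigma'}$. By Lemma 10, the diffuse parts contribute $O(1)$ in total.

Divide the indices into $O(\log L)$ residue classes, so that within each class any two $R_i$ differ by a factor of at least $L^{C_1+2}$. Within a class, slabs belonging to different $i$ have separation at least $L^{C_1}$. By Lemmas 9 and 10, each class contributes $O(1)$. This proves (16).

Let $G^*$ be the decreasing rearrangement of $G_f$ restricted to a large ball $B$. Put $z_i=2^{i(s-1)}G^*(2^{is})$. There are sets $X_i\subset B$ with $|X_i|\le2^{is}$ and $z_i\le2^{-i}\int_{X_i}G_f$. By (16), the $N$th largest $z_i$ is $O(N^{-1}\log(2N))$. Since $G_f\lesssim1$ and $p_k/2=s/(s-1)>1$,
$$\int_BG_f^{p_k/2}\lesssim1+\sum_{i\ge0}z_i^{s/(s-1)}\lesssim1.$$
The bound is uniform in $B$, so (1) holds at $p=p_k$. Larger $p$ follow from the trivial $L^\infty$ bound. ∎
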